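\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\bold}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tX}{\widetilde{X}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Ergodic periodic billiards with logarithmic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\bold{General context.} A polygonal billiard table is rational if the linear parts of the reflections in its sides generate a finite group. Each trajectory then uses finitely many directions, and the phase space breaks into invariant surfaces, one for each initial direction. For compact tables, Kerckhoff, Masur and Smillie proved that the flow is ergodic in almost every direction \cite{KMS}.

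Much less is known for unbounded periodic tables. These include the periodic wind-tree model and the polygonal channels used in physics as models of transport \cite{ARV, SL}. One asks whether the flow is ergodic \cite{CG}, and how fast a trajectory moves away from its starting point. In the examples that have been understood, the flow is non-ergodic in almost every direction, and the displacement grows like a positive power of time. To our knowledge it has remained open whether any periodic polygonal billiard is ergodic in almost every direction, and whether the diffusion exponent can be zero.

We answer both questions with an explicit table. The method comes from the work of Mirzakhani and Wright on orbit closures of triangles \cite{MW}. They compute the second fundamental form of the Hodge bundle at an unfolding, one eigenspace of the rotation group at a time, and use it to decide which subspaces of cohomology can be invariant. We apply this to the eigenvalue $1$. That eigenspace is zero for triangles, but for a periodic table it contains the classes that record the displacement.

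\bold{Statement of main results.} Let $\cS$ be the region between the two walls that have period $(2,0)$ and pass through the successive vertices
$$(0,0),\ \left(\tfrac32,\tfrac{\sqrt3}2\right),\ (2,0)\qquad\text{and}\qquad \left(\tfrac12,\tfrac{\sqrt3}2\right),\ (1,\sqrt3),\ \left(\tfrac52,\tfrac{\sqrt3}2\right).$$
See Figure \ref{F:channels}. Its angles are $\frac\pi2$ and $\frac{3\pi}2$.

\begin{figure}[h]
\begin{tikzpicture}[scale=0.8, thick]
\draw (0,0)--(1.5,.866)--(2,0)--(3.5,.866)--(4,0)--(5.5,.866)--(6,0);
\draw (.5,.866)--(1,1.732)--(2.5,.866)--(3,1.732)--(4.5,.866)--(5,1.732)--(6.5,.866);
\begin{scope}[xshift=8cm]
\draw (0,0)--(1,1)--(2,0)--(3,1)--(4,0)--(5,1)--(6,0);
\draw (0,2)--(6,2);
\foreach \x in {0,2,4,6} \draw (\x,2)--(\x,1);
\end{scope}
\end{tikzpicture}
\caption{Left: the channel $\cS$. Right: the simplest member of the family in Lemma \ref{L:squares}.}
\label{F:channels}
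\end{figure}

\begin{thm}\label{T:ergodic}
The billiard flow in $\cS$ is ergodic in almost every direction.
\end{thm}

\begin{thm}\label{T:log}
There is a constant $C$ such that every unit speed billiard path in $\cS$ satisfies
$$|x(t)-x(0)|\le C\log(2+t).$$
There are paths of arbitrarily large length $t$ with $|x(t)-x(0)|\geq C^{-1}\log t$.
\end{thm}

Thus almost every light ray in $\cS$ is dense, yet every ray, in every direction, needs time exponential in $R$ to advance a distance $R$. We prove both theorems for an infinite family of channels as well.

Say that a rational periodic table \emph{diffuses polynomially} if there is $c>0$ such that, for almost every direction, every trajectory in that direction that is defined for all positive time satisfies
$$\limsup_{t\to\infty}\frac{\log|x(t)-x(0)|}{\log t}\geq c.$$
The eigenspace computation also gives a general criterion for this. Angles are measured inside the table, and a corner is reflex if its angle exceeds $\pi$.

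\begin{thm}\label{T:obtuse}
Let $\cP$ be a rational periodic table all of whose angles exceed $\frac\pi2$. Then $\cP$ diffuses polynomially in each of the following cases.
\begin{enumerate}
\item $\cP$ is a channel.
\item $\cP$ is a wind-tree table with $s$ obstacles and more than $6s$ reflex corners per period.
\item $\cP$ is a wind-tree table with one obstacle per period, and this obstacle is centrally symmetric.
\end{enumerate}
\end{thm}

For instance, (2) applies to every rational, doubly periodic arrangement of disjoint convex obstacles with at least seven sides each. The table $\cS$ shows that the bound $\frac\pi2$ cannot be weakened to a non-strict inequality.

\bold{A dichotomy for periodic tables.} One period of a rational table unfolds to a compact translation surface $X$, and the displacement of trajectories is recorded by a subspace $V\subset H^1(X,\bR)$. We call the table \emph{isometric} if every class in $V$ has constant Hodge norm along the $SL(2,\bR)$ orbit of $X$. The next result reduces Theorems \ref{T:ergodic} and \ref{T:obtuse} to Hodge theory.

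\begin{thm}\label{T:dichotomy}
If a rational periodic table is isometric, its billiard flow is ergodic in almost every direction. If it is not isometric, it diffuses polynomially.
\end{thm}

\bold{Relation to previous results.} Delecroix, Hubert and Leli\`evre showed that the classical periodic wind-tree model has diffusion exponent $\frac23$ \cite{DHL}. Answering a question of Yoccoz, Delecroix and Zorich found right-angled obstacles with arbitrarily small positive exponents \cite{DZ}. Fougeron treated generic families of right-angled obstacles \cite{Fou}. Theorem \ref{T:obtuse} allows arbitrary denominators and needs no genericity assumption on the table.

Fr\k{a}czek and Ulcigrai proved non-ergodicity in almost every direction for the wind-tree model and for strips with periodic barriers \cite{FU1}; see also \cite{FH}. Exceptional ergodic directions are constructed in \cite{CG, FU2}. Ergodicity in almost every direction was known for generic non-periodic wind-tree tables \cite{MT}, and for some periodic translation surfaces \cite{HHW, HW}.

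The closest earlier work is that of Fr\k{a}czek and Schmoll \cite{FS}. They proved that vanishing Lyapunov exponents imply ergodicity for $\bZ^d$-covers of half-translation surfaces, and used this to build ergodic systems of Eaton lenses. The first half of Theorem \ref{T:dichotomy} is a version of their criterion, and the second half assembles arguments of Zorich, Forni, and Chaika and Eskin. We include proofs of both. That pillowcase covers branched over only three corners have vanishing exponents is known from the examples of Forni and Matheus \cite{FM} and the work of Grivaux and Hubert \cite{GH}. The new points are that this degeneracy occurs for planar billiards, the uniform bound in Theorem \ref{T:log}, and the obstruction in Theorem \ref{T:obtuse}.

\bold{Outline of the paper.} Section \ref{S:background} recalls unfoldings and the variation of the Hodge norm. Section \ref{S:prep} shows that $\cS$ is isometric, by pushing the second fundamental form down to a sphere. Section \ref{S:main} deduces Theorems \ref{T:ergodic} and \ref{T:log}, assuming Theorem \ref{T:dichotomy}, which is proved in Section \ref{S:dichotomy}. Section \ref{S:obtuse} proves Theorem \ref{T:obtuse} by exhibiting forms on which the second fundamental form equals the area.

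\bold{Open problems.} All of our ergodic examples are periodic in one direction only, and Theorem \ref{T:obtuse} does not cover all convex obstacles. We do not know the answers to the following.

\begin{quest}
Is there an isometric doubly periodic table? Does every rational wind-tree table with convex obstacles diffuse polynomially?
\end{quest}

\begin{quest}
Up to similarity, is $\cS$ the only isometric channel with no angle equal to $2\pi$?
\end{quest}

\section{Background and notation}\label{S:background}

\bold{Tables.} A periodic table is a connected open subset of $\bC$, with locally finite polygonal boundary, on which a group of translations $\Lambda\cong\bZ$ or $\bZ^2$ acts discretely with bounded quotient. We denote its completion in the path metric by $\cP$, and set $P=\cP/\Lambda$. Thus the two faces of a thin barrier are different sides, and the tip of a barrier is a corner of angle $2\pi$.

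The table is a \emph{channel} if $\Lambda\cong\bZ$ and $P$ is an annulus. It is a \emph{wind-tree table} if $\Lambda\cong\bZ^2$ and it is the complement of a family of disjoint closed polygonal discs, called obstacles.

Let $s_e$ be the linear part of the reflection in a side $e$, and let $\Gamma$ be the group generated by the $s_e$. We assume throughout that $\Gamma$ is finite, of order $2k$. The billiard flow in direction $u$ is the restriction of the flow to $\cP\times\Gamma u$. It preserves Lebesgue measure, and is ergodic if every invariant set is null or conull.

\bold{Unfoldings.} Let $\tX$ be the quotient of $\Gamma\times\cP$ in which $(\gamma,z)$ is identified with $(\gamma s_e,z)$ for $z\in e$. The charts $(\gamma,z)\mapsto\gamma z$ make $\tX$ a connected translation surface, and its straight line flows are the directional billiard flows. The quotient $X=\tX/\Lambda$ is compact. We write $\omega$ for its Abelian differential, and $x+\lambda$ for the action of $\lambda\in\Lambda$ on $\tX$.

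The covering $\pi:\tX\to X$ is unramified, and corresponds to a surjection $f:H_1(X,\bZ)\to\Lambda$. Let $V\subset H^1(X,\bR)$ be the span of the coordinates of $f$. The position map $h(\gamma,z)=z$ is $1$-Lipschitz and satisfies $h(x+\lambda)=h(x)+\lambda$.

Left multiplication by the rotation $\zeta=e^{2\pi i/k}\in\Gamma$ defines an automorphism $T$ of $X$ with $T^*\omega=\zeta\omega$. The quotient $Y=X/\langle T\rangle$ is the double of $P$. Classes in $V$ are pulled back from $P$, and hence from $Y$. Over a corner of angle $\pi n/m$, in lowest terms, $X\to Y$ has ramification index $m$ and $\omega$ vanishes to order $n-1$.

\bold{The Hodge norm.} For $v\in H^1(X,\bR)$, let $\alpha_v$ be the holomorphic one-form whose real part represents $v$. The Hodge norm is given by $\|v\|^2=\frac i2\int\alpha_v\wedge\overline{\alpha_v}$. We identify the cohomology of $gX$ with that of $X$ for $g\in SL(2,\bR)$. Then $\|v\|_{gX}$ is a function on the hyperbolic plane $SO(2)\backslash SL(2,\bR)$, which we call the disc of $X$. Put $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $r_\theta$ be rotation by $\theta$.

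The second fundamental form is the bilinear form on holomorphic one-forms given by
$$B_\omega(\alpha,\beta)=\frac i2\int_X\alpha\beta\,\frac{\overline\omega}{\omega}.$$
The following is proved in \cite[Sections 2 and 5]{Fo}; see also \cite[Section 2]{FMZ}.

\begin{thm}[Forni]\label{T:Forni}
Let $v,w\in H^1(X,\bR)$ with $v\neq0$.
\begin{enumerate}
\item The derivative along $g_t$ of the Hodge inner product of $v$ and $w$ is a universal multiple of $\Re B_\omega(\alpha_v,\alpha_w)$, and $|\frac d{dt}\log\|v\||\le1$.
\item The function $\log\|v\|$ is real analytic and subharmonic on the disc of $X$. Its Laplacian vanishes at a point if and only if $B(\alpha_v,\cdot)=0$ at that point.
\end{enumerate}
\end{thm}

Following \cite{AEM}, let $F(X)$ be the space of $v$ such that $B(\alpha_v,\cdot)=0$ at every point of the disc. By Theorem \ref{T:Forni}, $F(X)$ is exactly the set of classes of constant Hodge norm, and its Hodge orthogonal complement $W(X)$ is the same at all points of the disc. A table is isometric if and only if $V\subset F(X)$.

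\bold{Equidistribution.} Fix a compactly supported probability measure $\mu$ on $SL(2,\bR)$ that is absolutely continuous and bi-invariant under $SO(2)$. We use the following consequence of \cite{EMM} and \cite[Theorems 1.1 and 2.1]{CE}. (If $X$ is a torus, mark a point on it.)

\begin{thm}[Eskin-Mirzakhani-Mohammadi, Chaika-Eskin]\label{T:CE}
Let $X$ have unit area, and let $\cM$ be the closure of its $SL(2,\bR)$ orbit in its stratum. There is a probability measure $\nu$ with support $\cM$ such that:
\begin{enumerate}
\item for almost every $\theta$, the ray $g_tr_\theta X$, $t\geq0$, is equidistributed with respect to $\nu$;
\item if $b_1,b_2,\ldots$ are independent with law $\mu$, then almost surely the sequence $b_n\cdots b_1X$ is equidistributed with respect to $\nu$.
\end{enumerate}
\end{thm}

\section{Preparation for the proof of Theorems \ref{T:ergodic} and \ref{T:log}}\label{S:prep}

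We start with the rule from \cite[Proposition 7.3]{MW} that says which eigenspaces are paired by $B$.

\begin{lem}\label{L:rule}
Suppose $S$ is an automorphism of a translation surface with $S^*\omega=\xi\omega$. If $S^*\alpha=\xi^a\alpha$ and $S^*\beta=\xi^b\beta$, then $B_\omega(\alpha,\beta)=0$ unless $\xi^{a+b}=\xi^2$.
\end{lem}

\begin{proof}
Pulling back by $S$ preserves the integral and multiplies the integrand by $\xi^{a+b-2}$.
\end{proof}

Call a channel $\cP$ \emph{admissible} if $-1\in\Gamma$ and there is a $\Gamma$-invariant lattice $L\subset\bC$ containing $\Lambda$ such that:
\begin{enumerate}
\item[(A1)] every side lies on a line through a point of $L$;
\item[(A2)] every corner lies in $\frac12L$;
\item[(A3)] every point of $\cP$ that lies in $L$ is a corner of angle $\frac\pi2$.
\end{enumerate}

Fix an admissible channel. Let $\iota(\gamma,z)=(-\gamma,z)$ and $Z=X/\iota$. Let $\Pi=(\bC/L)/\pm1$. This is a sphere with four corners, namely the images of $\frac12L$. Write $p$ for the image of $0$, and $c_1,c_2,c_3$ for the other three.

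\begin{lem}\label{L:three}
The formula $\tau(\gamma,z)=\gamma z$ defines a translation covering $\tau:X\to\bC/L$, branched only over $\frac12L$. The induced map $Z\to\Pi$ is branched only over $c_1,c_2,c_3$.
\end{lem}

\begin{proof}
Suppose the side $e$ lies on a line through $\ell\in L$. For $z\in e$ we have $s_ez-z=s_e\ell-\ell\in L$. Since also $\Lambda\subset L$, the map $\tau$ is well defined. It can ramify only at corners, and these map to $\frac12L$ by (A2). Because $\tau\circ\iota=-\tau$, it descends to a map $Z\to\Pi$, which is unramified away from the corners of $\Pi$.

Suppose $\tau(\gamma,z)=0$. Then $z\in L$, so $z$ is a corner of angle $\frac\pi2$ by (A3). Hence $\omega$ does not vanish at $(\gamma,z)$, and $\tau$ is a local isomorphism there. The reflections in the two sides at $z$ have product $-1$, so $\iota$ fixes $(\gamma,z)$. Therefore $Z\to\Pi$ is a local isomorphism at the image of this point.
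\end{proof}

\begin{prop}\label{P:isometric}
Admissible channels are isometric.
\end{prop}

\begin{proof}
Let $v\in V$ and $g\in SL(2,\bR)$. The involution $\iota$ is holomorphic on $gX$ and negates its Abelian differential, which we again call $\omega$. The map $gZ\to g\Pi$ is branched over only three points. We must show that $B_\omega(\alpha_v,\beta)=0$ for every holomorphic one-form $\beta$ on $gX$.

The class $v$ is $\iota$-invariant, so $\alpha_v$ is too. By Lemma \ref{L:rule} we may assume that $\beta$ is $\iota$-invariant. Then $\alpha_v$ and $\beta$ descend to holomorphic one-forms on $gZ$. The form $\omega^2$ is the pullback of a quadratic differential $q$ on $g\Pi$, and $\overline\omega/\omega$ is the pullback of $\overline q/|q|$. Hence
$$B_\omega(\alpha_v,\beta)=i\int_{g\Pi}\operatorname{tr}(\alpha_v\beta)\,\frac{\overline q}{|q|},$$
where $\operatorname{tr}$ is the sum over the sheets of $gZ\to g\Pi$.

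The trace of a holomorphic quadratic differential is integrable, and is holomorphic away from the branch values. So $\operatorname{tr}(\alpha_v\beta)$ has at most three poles, all simple. A quadratic differential on the sphere with this property is zero.
\end{proof}

\begin{lem}\label{L:S}
The channel $\cS$ is admissible.
\end{lem}

\begin{proof}
Let $L$ be spanned by $(2,0)$ and $(1,\sqrt3)$. The sides of $\cS$ make angles $\pm\frac\pi6$ and $\pm\frac\pi3$ with the horizontal. So $\Gamma$ is the dihedral group of order $12$ that preserves $L$. The points of $L$ in $\cS$ are $(2j,0)$ and $(2j+1,\sqrt3)$ for $j\in\bZ$. These are the corners of angle $\frac\pi2$, and every side has one of them as an endpoint. The remaining corners are translates of $\frac12(3,\sqrt3)$ and $\frac12(1,\sqrt3)$, which lie in $\frac12L$.
\end{proof}

\begin{lem}\label{L:squares}
There are infinitely many admissible channels.
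\end{lem}

\begin{proof}
Let $L=2\bZ[i]$, and tile the plane by squares with vertices in $L$. Choose any bi-infinite periodic self-avoiding path of squares, with consecutive squares sharing an edge. Cut each square of the path into four triangles along its diagonals. Keep the triangles met in going clockwise from the entry edge to the exit edge, inclusive, and join consecutive ones along their common half-diagonals.

On each exit edge, open the half that comes later in the clockwise order. For the next square, this is the half of the entry edge that comes earlier. Declare all other boundary segments of the kept triangles to be walls. The result is a channel, and (A1) and (A2) are clear.

Each point of the channel in $L$ is a corner made of exactly two angles of $\frac\pi4$. They belong either to consecutive triangles of one square, or to the two triangles along an opened half-edge. This gives (A3), and shows that $-1\in\Gamma$. The group $\Gamma$ preserves $L$ because all walls are horizontal, vertical or diagonal.
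\end{proof}

\begin{rem}
For $\cS$, the rotation $T$ has order $6$. It does not survive affine deformation, which is why Proposition \ref{P:isometric} uses only $\iota=T^3$. Dividing $Z$ by the glide symmetry of $\cS$ gives a triple cover of $\Pi$, totally ramified over the $c_i$. So $X$ is a double cover of the genus $4$ surface of \cite{FM}. We will not use this.
\end{rem}

\section{Proof of Theorems \ref{T:ergodic} and \ref{T:log}}\label{S:main}

We prove both theorems for an arbitrary admissible channel. Theorem \ref{T:ergodic} follows from Proposition \ref{P:isometric} and Theorem \ref{T:dichotomy}, so we turn to Theorem \ref{T:log}.

Identify $\Lambda$ with $\bZ$, so that $f\in H^1(X,\bZ)$. Apply a linear map taking $\frac12L$ to $\bZ^2$. This changes lengths by a bounded factor, and by Lemma \ref{L:three} it makes $X$ square-tiled.

\begin{lem}\label{L:finite}
The class $f$ vanishes on the core curve of every cylinder of $X$. Up to isomorphism, the $SL(2,\bZ)$ orbit of the pair $(X,f)$ is finite.
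\end{lem}

\begin{proof}
If a cylinder has modulus $M$ and core curve $\gamma$, the Cauchy-Schwarz inequality gives $M f(\gamma)^2\le\|f\|^2$. On the disc of $X$ the right side is constant, while $M$ is unbounded. So $f(\gamma)=0$.

There are finitely many square-tiled surfaces with a given number of squares. Each carries finitely many integral classes of Hodge norm $\|f\|$.
\end{proof}

For each pair $(X',f')$ in this finite orbit, let $\tX'$ be the corresponding $\bZ$-cover. Choose a continuous function $h':\tX'\to\bR$ with $h'(x+1)=h'(x)+1$. For $(X,f)$ itself we use the position along the channel. The transverse position is bounded and can be ignored.

The \emph{drift} of a segment in $\tX'$ is the absolute value of the difference of $h'$ at its endpoints. By Lemma \ref{L:finite}, every row and every column of squares in $\tX'$ closes up. There are finitely many rows and columns modulo $\bZ$, so the oscillation of $h'$ on each of them is at most some constant $C_0$.

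\begin{lem}\label{L:shear}
There is a constant $C_1$ with the following property. Let $A$ be any integer power of $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or of its transpose, and let $(X'',f'')=A(X',f')$. Then there is an affine map $\tX'\to\tX''$ with derivative $A$ that changes the drift of every segment by at most $C_1$.
\end{lem}

\begin{proof}
We treat $U$; the transpose is the same. Let $m$ be a common multiple of the circumferences of all rows of all the $X'$. Then $U^m$ is the derivative of an affine automorphism $\phi$ of $\tX'$ that fixes the boundary of each row pointwise. Every power of $\phi$ preserves each row, and so changes $h'$ by at most $C_0$.

Write $A=U^j(U^m)^l$ with $0\le j<m$. For each of the finitely many choices of $(X',f')$ and $j$, fix an affine map $\psi:\tX'\to\tX''$ that has derivative $U^j$ and commutes with $\bZ$. The function $h''\circ\psi-h'$ is continuous and $\bZ$-invariant, hence bounded. The map $\psi\circ\phi^l$ has the required property.
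\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T:log}]
A billiard path of length $t$ unfolds to a straight segment in $\tX$. Its holonomy $(a,b)$ has size $O(t)$.

If $\min(|a|,|b|)\le1$, the segment is a union of at most two pieces, each contained in a closed row or column. Its drift is then at most $2C_0$.

Otherwise, suppose for instance that $|a|\geq|b|>1$. A power of $U$ replaces $a$ by a number of absolute value at most $|b|/2$. So one application of Lemma \ref{L:shear} at least halves $\min(|a|,|b|)$, and changes the drift by at most $C_1$. After $O(\log(2+t))$ steps we are in the first case.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T:log}]
Let $\widetilde Z=\tX/\iota$. The position map and the action of $\bZ$ descend to $\widetilde Z$. By Lemma \ref{L:three}, $\widetilde Z\to\Pi$ is a covering away from the $c_i$. Choose $\tilde p\in\widetilde Z$ over $p$, and a path from $\tilde p$ to $\tilde p+1$ that avoids the points over the $c_i$. It projects to a loop $\ell$ in $\Pi\setminus\{c_1,c_2,c_3\}$.

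Every mapping class of $\Pi$ that fixes the four corners has an affine representative \cite[Section 2.2]{FaM}. Apply this to the class that pushes $p$ around $\ell$. We obtain an isotopy from the identity to an affine map $\phi$, which fixes the $c_i$ throughout and drags $p$ along $\ell$. Lift the isotopy to $\widetilde Z$, starting from the identity. It ends at an affine map $\tilde\phi$ that commutes with $\bZ$, fixes every point over the $c_i$, and sends $\tilde p$ to $\tilde p+1$.

Let $e$ be an edge of a square, joining $\tilde p$ to a point over some $c_i$. The straight segment $\tilde\phi^n(e)$ has length at most $\|D\phi\|^n$ and drift at least $n-O(1)$. Its interior contains no point over a corner of $\Pi$, so it is a billiard path. Letting $n\to\infty$ gives the result.
\end{proof}

\section{Proof of Theorem \ref{T:dichotomy}}\label{S:dichotomy}

We now allow any rational periodic table, scaled so that $X$ has unit area. Write $\varphi$ and $\psi$ for the vertical and horizontal flows on $r_\theta X$ and on its cover. The first lemma is a form of the standard renormalization argument; compare \cite{Z, DHL, FS}.

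\begin{lem}\label{L:loops}
For almost every $\theta$ there are a constant $C$, times $t_n\to\infty$, and classes $\xi^n_1,\ldots,\xi^n_N$ generating $H_1(X,\bZ)$ for each $n$, with the following properties.
\begin{enumerate}
\item For all $v\in H^1(X,\bR)$,
$$C^{-1}\|v\|_{g_{t_n}r_\theta X}\le\max_j|v(\xi_j^n)|\le C\|v\|_{g_{t_n}r_\theta X}.$$
\item For each $j$ and $n$ there are an open set $E^n_j\subset r_\theta X$ of area at least $C^{-1}$, and numbers $0<T^n_j\le Ce^{t_n}$ and $|\delta^n_j|\le Ce^{-t_n}$, such that
$$\varphi_{T^n_j}(x)=\psi_{\delta^n_j}(x)+f(\xi^n_j)\qquad\text{for all }x\in\pi^{-1}(E^n_j).$$
\item Every vertical segment of length $Ce^{t_n}$ in $r_\theta X$ meets every $E^n_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a rotation $X_0$ of $X$ with no vertical saddle connection. Then every infinite vertical ray on $X_0$ is dense. By Theorem \ref{T:CE}(1), for almost every $\theta$ there are $t_n\to\infty$ such that $X_n=g_{t_n}r_\theta X$ converges to $X_0$.

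Take a horizontal segment $I$ in $X_0$ that avoids the singularities. For each interval of continuity of the first return map to $I$, follow one vertical segment from that interval back to $I$, and close it up along $I$. The resulting loops $\xi_1,\ldots,\xi_N$ generate $H_1(X_0,\bZ)$ \cite{Z}. For large $n$, transport them to $X_n$ by a nearly isometric homeomorphism, and call their classes $\xi_j^n$. Continuity of the Hodge norm gives (1).

Let $(-\delta,T)$ be the holonomy of $\xi_j^n$ on $X_n$. It converges to the holonomy of $\xi_j$. Let $x$ lie in a disc of small fixed radius about the initial point of the transported loop. Move from $x$ vertically by $T$ and then horizontally by $-\delta$. This path stays close to the transported loop and has the same holonomy. So it avoids the singularities, closes up, and represents $\xi_j^n$. Let $E_j^n$ be the image of the disc under $g_{-t_n}$. This gives (2).

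If (3) failed for every $C$, there would be vertical segments on a subsequence of the $X_n$, with lengths tending to infinity, that avoid one of these discs. They would accumulate on a bi-infinite vertical path in $X_0$ that avoids an open disc. This path meets at most one singularity, because $X_0$ has no vertical saddle connection. So it contains a dense ray, which is a contradiction.
\end{proof}

The next argument is the method of essential values, as used in \cite{FS}.

\begin{proof}[Proof of Theorem \ref{T:dichotomy} for isometric tables]
Take $\theta$ as in Lemma \ref{L:loops}, and such that the vertical flow on $r_\theta X$ is ergodic. Almost every $\theta$ qualifies, by \cite{KMS}. Since the classes in $V$ have constant norm, Lemma \ref{L:loops}(1) shows that the elements $f(\xi^n_j)\in\Lambda$ are bounded. After passing to a subsequence, $f(\xi_j^n)=\lambda_j$ is independent of $n$. The $\lambda_j$ generate $\Lambda$, because $f$ is surjective.

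Let $A\subset\tX$ be a $\varphi$-invariant measurable set. Fix $j$, and let
$$A'=\{x:1_A(x)\neq1_A(x+\lambda_j)\}.$$
We claim that $A'$ is null. If not, $\pi(A')$ is an invariant set of positive area, so it has full area. Choose a compact set $K\subset\tX$ such that $\pi(A'\cap K)$ has area greater than $1-\frac1{2C}$. Then $A'\cap K\cap\pi^{-1}(E_j^n)$ has area at least $\frac1{2C}$ for every $n$.

For almost every $x$ in this set, the invariance of $A$ and Lemma \ref{L:loops}(2) give
$$1_A\big(\psi_{\delta^n_j}(x+\lambda_j)\big)=1_A(x)\neq1_A(x+\lambda_j).$$
But $\delta_j^n\to0$, so $1_A\circ\psi_{\delta_j^n}\to1_A$ in $L^1(K+\lambda_j)$. This contradiction proves the claim.

Hence $A$ is $\Lambda$-invariant up to a null set. It descends to an invariant subset of $r_\theta X$, and so it is null or conull.
\end{proof}

For the other half we need growth of one specified class. The proof follows the random walk approach of \cite{CE}.

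\begin{lem}\label{L:growth}
If $v\notin F(X)$, there is $c>0$ such that for almost every $\theta$,
$$\liminf_{t\to\infty}\frac1t\log\|v\|_{g_tr_\theta X}\geq c.$$
\end{lem}

\begin{proof}
The splitting $F(X)\oplus W(X)$ is orthogonal at every point of the disc. So we may replace $v$ by its component in $W(X)$, which is nonzero. For a translation surface $x$ and a nonzero class $w$, put
$$d(x,w)=\int\log\frac{\|w\|_{bx}}{\|w\|_x}\,d\mu(b).$$
This is an average over circles centered at $x$, so $d\geq0$ by subharmonicity. If $d(x,w)=0$, then $\log\|w\|$ is harmonic near $x$, and hence on the whole disc by analyticity. In that case $w\in F(x)$, by Theorem \ref{T:Forni}(2).

We claim there are $\varepsilon>0$ and a neighborhood $\mathcal U$ of $X$ in the stratum such that $d(x,w)\geq\varepsilon$ whenever $x\in\mathcal U$ is in the orbit of $X$ and $w\in W(x)$ is nonzero. Otherwise there are points $x_n\to X$ in the orbit, and unit vectors $w_n\in W(x_n)$, with $d(x_n,w_n)\to0$. Trivialize cohomology near $X$, and pass to a subsequence along which $w_n$ and $F(x_n)$ converge. By continuity of $B$, the limit of $F(x_n)$ is contained in $F(X)$. It has the same dimension, so it equals $F(X)$. Thus the limit $w$ of the $w_n$ is a unit vector in $W(X)$ with $d(X,w)=0$. This is impossible, and the claim follows.

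Now let $x_n=b_n\cdots b_1X$ be the random walk. The sequence
$$\log\|v\|_{x_n}-\sum_{j<n}d(x_j,v)$$
is a martingale. Its increments are bounded, by Theorem \ref{T:Forni}(1), so it is almost surely $o(n)$. By Theorem \ref{T:CE}(2), the walk visits $\mathcal U$ with lower frequency at least $\nu(\mathcal U)>0$. Therefore, almost surely,
$$\liminf_{n\to\infty}\frac1n\log\|v\|_{x_n}\geq\varepsilon\,\nu(\mathcal U).$$

Finally, the walk tracks a geodesic sublinearly (see \cite{CE}). That is, there are a constant $l>0$ and a uniformly distributed random angle $\theta$ such that the distance from $x_n$ to $g_{ln}r_\theta X$ in the disc is almost surely $o(n)$. Since $\log\|v\|$ is Lipschitz on the disc, the lemma holds with $c=\varepsilon\nu(\mathcal U)/l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dichotomy} for tables that are not isometric]
Choose $v\in V$ outside $F(X)$, and take $\theta$ as in Lemmas \ref{L:loops} and \ref{L:growth}. By Lemma \ref{L:loops}(1), for each $n$ there is $j$ with $|f(\xi_j^n)|\geq e^{(c-o(1))t_n}$.

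By Lemma \ref{L:loops}(3), any infinite vertical trajectory enters $E_j^n$ before time $Ce^{t_n}$. By Lemma \ref{L:loops}(2), its position then changes by $f(\xi_j^n)+o(1)$ within a further time $Ce^{t_n}$. So at some time $t\le2Ce^{t_n}$ its distance from its starting point is at least $e^{(c-o(1))t_n}$. These times tend to infinity, and the theorem follows.
\end{proof}

\section{Tables with obtuse angles}\label{S:obtuse}

In this section all angles of the table exceed $\frac\pi2$, and we prove Theorem \ref{T:obtuse}. By Theorem \ref{T:dichotomy}, it is enough to find $v\in V$ such that $B_\omega(\alpha_v,\cdot)\neq0$ on $X$ itself.

The form $\alpha_v$ is $T$-invariant, and we also regard it as a form on $Y$. By Lemma \ref{L:rule}, it can pair only with the $\zeta^2$-eigenspace of $T$. We produce elements of that eigenspace from vector fields on $Y$. Let $D$ be the reduced divisor on $Y$ formed by the reflex corners.

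\begin{lem}\label{L:fields}
Let $\eta$ be a meromorphic vector field on $Y$ whose poles are simple and lie in $D$, and pull it back to $X$. Then the contraction $\beta=\omega^2\eta$ is a holomorphic one-form on $X$, and
$$B_\omega(\alpha_v,\beta)=\int_X\alpha_v(\eta)\,dA,$$
where $dA=\frac i2\omega\wedge\overline\omega$.
\end{lem}

\begin{proof}
Holomorphy is in question only over the corners. Consider a corner of angle $\pi n/m$, at which $\eta$ has a pole of order at most $e\in\{0,1\}$. The pullback of $\eta$ has order at least $1-m(e+1)$, so $\beta$ has order at least $2n-1-m(e+1)$. This is non-negative exactly when $n/m>(e+1)/2$. For $e=0$ that says that the angle exceeds $\frac\pi2$, and for $e=1$ that the corner is reflex.

The formula follows by substituting $\beta$ into the definition of $B_\omega$.
\end{proof}

Consequently it suffices to find classes $v_j\in V$, and vector fields $\eta_j$ as in Lemma \ref{L:fields}, with
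\begin{equation}\label{E:one}
\sum_j\alpha_{v_j}(\eta_j)=1.
\end{equation}
For then $\sum_jB_\omega(\alpha_{v_j},\omega^2\eta_j)$ is the area of $X$, which is not zero.

For a wind-tree table with $s$ obstacles per period, $P$ is a torus with $s$ holes. So the canonical bundle $K$ of $Y$ has degree $2s$. The boundary of $P$ consists of $s$ circles, which form the fixed locus of an antiholomorphic involution $\rho$ of $Y$.

\begin{lem}\label{L:zeros}
For a wind-tree table and nonzero $v\in V$, the zeros of $\alpha_v$ on $Y$ are simple, and they consist of exactly two points on each boundary circle. If $v_1,v_2$ is a basis of $V$, then $\alpha_{v_1}$ and $\alpha_{v_2}$ have no common zero.
\end{lem}

\begin{proof}
Since $v$ is $\rho$-invariant, $\rho^*\alpha_v=\overline{\alpha_v}$. So $\alpha_v$ restricts to a real one-form on each boundary circle. That circle lifts to a closed curve in the plane, so the integral of $\alpha_v$ over it is zero. Hence $\alpha_v$ changes sign at least twice on each of the $s$ circles. This accounts for all $2s$ of its zeros.

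A common zero of $\alpha_{v_1}$ and $\alpha_{v_2}$ would lie on a boundary circle. Both forms are real along that circle, so some nonzero real combination of them would have a double zero. This contradicts the first statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:obtuse}]
In case (1), $Y$ is a torus. For nonzero $v\in V$, the form $\alpha_v$ has no zeros on $Y$, and $\eta=1/\alpha_v$ solves \eqref{E:one}.

In case (2), let $v_1,v_2$ be a basis of $V$. By Lemma \ref{L:zeros} we can apply the base point free pencil trick. The map $(\eta_1,\eta_2)\mapsto\alpha_{v_1}(\eta_1)+\alpha_{v_2}(\eta_2)$ fits into an exact sequence
$$0\to K^{-2}(D)\to K^{-1}(D)^{\oplus2}\to\cO(D)\to0.$$
By Serre duality, $H^1(Y,K^{-2}(D))$ is dual to $H^0(Y,K^3(-D))$. This space is zero, since $\deg D>6s=\deg K^3$. So the section $1$ of $\cO(D)$ lifts to a global section of $K^{-1}(D)^{\oplus2}$, which solves \eqref{E:one}.

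In case (3), choose a reflex corner $z$; any vertex of the convex hull of the obstacle will do. The forms $\alpha_v$ are real along the boundary, so vanishing at $z$ is one real linear condition on $v$. Pick a nonzero $v$ that satisfies it. The central symmetry induces a holomorphic involution of $Y$ that negates $v$, and hence negates $\alpha_v$. So $\alpha_v$ also vanishes at the opposite corner, which is reflex as well. By Lemma \ref{L:zeros}, these two zeros are simple and there are no others. Thus $\eta=1/\alpha_v$ has simple poles in $D$, and it solves \eqref{E:one}.
\end{proof}

\begin{thebibliography}{KMS86}

\bibitem[ARV02]{ARV} D.~Alonso, A.~Ruiz, and I.~de~Vega, \emph{Polygonal billiards and transport: diffusion and heat conduction}, Phys. Rev. E \textbf{66} (2002).

\bibitem[AEM17]{AEM} A.~Avila, A.~Eskin, and M.~M\"oller, \emph{Symplectic and isometric $SL(2,\bR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. \textbf{732} (2017).

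\bibitem[CE15]{CE} J.~Chaika and A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. \textbf{9} (2015).

\bibitem[CG12]{CG} J.-P.~Conze and E.~Gutkin, \emph{On recurrence and ergodicity for geodesic flows on non-compact periodic polygonal surfaces}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem[DHL14]{DHL} V.~Delecroix, P.~Hubert, and S.~Leli\`evre, \emph{Diffusion for the periodic wind-tree model}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[DZ20]{DZ} V.~Delecroix and A.~Zorich, \emph{Cries and whispers in wind-tree forests}, in What's next? The mathematical legacy of William P. Thurston, Princeton Univ. Press, 2020.

\bibitem[EMM15]{EMM} A.~Eskin, M.~Mirzakhani, and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\bR)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

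\bibitem[FaM12]{FaM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[For02]{Fo} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem[FM08]{FM} G.~Forni and C.~Matheus, \emph{An example of a Teichm\"uller disk in genus 4 with degenerate Kontsevich-Zorich spectrum}, arXiv:0810.0023.

\bibitem[FMZ14]{FMZ} G.~Forni, C.~Matheus, and A.~Zorich, \emph{Lyapunov spectrum of invariant subbundles of the Hodge bundle}, Ergodic Theory Dynam. Systems \textbf{34} (2014).

\bibitem[Fou20]{Fou} C.~Fougeron, \emph{Diffusion rate of windtree models and Lyapunov exponents}, Bull. Soc. Math. France \textbf{148} (2020).

\bibitem[FH18]{FH} K.~Fr\k{a}czek and P.~Hubert, \emph{Recurrence and non-ergodicity in generalized wind-tree models}, Math. Nachr. \textbf{291} (2018).

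\bibitem[FS18]{FS} K.~Fr\k{a}czek and M.~Schmoll, \emph{On ergodicity of foliations on $\bZ^d$-covers of half-translation surfaces and some applications to periodic systems of Eaton lenses}, Comm. Math. Phys. \textbf{362} (2018).

\bibitem[FU14a]{FU1} K.~Fr\k{a}czek and C.~Ulcigrai, \emph{Non-ergodic $\bZ$-periodic billiards and infinite translation surfaces}, Invent. Math. \textbf{197} (2014).

\bibitem[FU14b]{FU2} K.~Fr\k{a}czek and C.~Ulcigrai, \emph{Ergodic directions for billiards in a strip with periodically located obstacles}, Comm. Math. Phys. \textbf{327} (2014).

\bibitem[GH14]{GH} J.~Grivaux and P.~Hubert, \emph{Loci in strata of meromorphic quadratic differentials with fully degenerate Lyapunov exponents}, J. Mod. Dyn. \textbf{8} (2014).

\bibitem[HHW13]{HHW} W.~P.~Hooper, P.~Hubert, and B.~Weiss, \emph{Dynamics on the infinite staircase}, Discrete Contin. Dyn. Syst. \textbf{33} (2013).

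\bibitem[HW13]{HW} P.~Hubert and B.~Weiss, \emph{Ergodicity for infinite periodic translation surfaces}, Compos. Math. \textbf{149} (2013).

\bibitem[KMS86]{KMS} S.~Kerckhoff, H.~Masur, and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem[MT16]{MT} A.~M\'alaga Sabogal and S.~Troubetzkoy, \emph{Ergodicity of the Ehrenfest wind-tree model}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016).

\bibitem[MW18]{MW} M.~Mirzakhani and A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018); arXiv:1608.02147.

\bibitem[SL06]{SL} D.~P.~Sanders and H.~Larralde, \emph{Occurrence of normal and anomalous diffusion in polygonal billiard channels}, Phys. Rev. E \textbf{73} (2006).

\bibitem[Zor06]{Z} A.~Zorich, \emph{Flat surfaces}, in Frontiers in number theory, physics, and geometry I, Springer, 2006.

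\end{thebibliography}

\end{document}
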